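\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Sp}{\mathbb S}
\newcommand{\cro}{\operatorname{cr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\title{An Obstruction to Untangling Knot Diagrams by Pass Moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pass move picks up a strand that runs over the rest of a knot diagram and lays it down along another route. These moves can have any length, and they are a central tool of the programs that simplify diagrams in practice. Diagrams of the unknot on which such programs get stuck have been found by computer, but they leave open whether a bounded number of extra crossings always suffices. We prove that it does not: some $n$-crossing diagrams of the unknot require $\Omega(\sqrt n)$ extra crossings even when all pass moves and flypes are allowed. The same bound holds for the much larger family of moves that lift a bounded number of arcs, however they are tangled with one another, and put them back in any isotopic position. The proof is self-contained. It rests on a certificate that bounds the number of crossings from below and can be rebuilt along almost any strand of the diagram, so that no single move destroys it.
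\end{abstract}

\section{Introduction}

A \textbf{knot} is a simple closed polygon in space, considered up to isotopy. It is usually given by a \textbf{diagram}, that is, a generic projection to the sphere in which the upper strand is recorded at each crossing. The most direct way to recognize the \textbf{unknot} is to modify a diagram step by step until no crossing is left. The three Reidemeister moves suffice for this, and Lackenby~\cite{Lackenby} proved that polynomially many of them do. However, as Goeritz~\cite{Goeritz} observed in 1934, the number of crossings sometimes has to go up before it can go down. Burton et al.~\cite{Hard} exhibit diagrams that need three extra crossings, while it follows from the work of Dynnikov~\cite{Dynnikov} that $O(n^2)$ extra crossings suffice for every $n$-crossing diagram of the unknot, see~\cite{HK}.

Many of the classical hard diagrams become easy once non-local moves are allowed. A \textbf{pass move} removes an arc that is the upper strand at each of its crossings, and replaces it by any other such arc with the same endpoints; the same can be done with an arc that is always the lower strand. A \textbf{flype} turns over a tangle with four ends, carrying a crossing from one side of it to the other. Pass moves drive the diagram simplification of SnapPy (see~\cite{HeLunel}) and the first phase of the recent simplifier of Cantarella, Schumacher and Shonkwiler~\cite{CSS}. The latter authors raise the question of whether the unknot can always be untangled by pass moves along which the number of crossings never increases. More generally, one can ask whether some fixed number of extra crossings is always enough.

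\subparagraph*{Our results.} We show that the answer to both questions is negative.

\begin{theorem}\label{T:pass}
There is a constant $c>0$ such that for infinitely many $n$, there is an $n$-crossing diagram of the unknot with the following property. Every sequence of Reidemeister moves, flypes and pass moves leading from it to a diagram with fewer than $n$ crossings goes through a diagram with more than $n+c\sqrt n$ crossings.
\end{theorem}

One could hope to get around Theorem~\ref{T:pass} by moving several strands at once, or by lifting a whole tangle off the diagram and putting it down elsewhere. We rule this out as well. Informally, a \textbf{$w$-pass} lifts at most $w$ arcs which together lie over (or under) the rest of the diagram, and puts them back in any isotopic position. The arcs may be long, and may cross themselves and each other in any way. We only ask that their crossings with one another make up at most two thirds of all crossings, since otherwise one could lift almost the whole knot and untangle it in one step. The precise definition is in Section~\ref{S:prelim}. The moves in Theorem~\ref{T:pass} are essentially $3$-passes, and our main result is the following.

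\begin{theorem}\label{T:main}
For every $w$ there is a constant $C_w$ such that for every integer $k\geq 1$, there is a diagram of the unknot with $n\leq C_wk^2$ crossings with the following property. Every sequence of $w$-passes leading from it to a diagram with fewer than $n$ crossings goes through a diagram with more than $n+k$ crossings.
\end{theorem}

The same examples apply to every knot type.

\begin{corollary}\label{C:all}
For every knot $K$ and every $w$, there are diagrams of $K$ with arbitrarily large numbers $n$ of crossings that require $\Omega(\sqrt n)$ extra crossings to be transformed into a minimal diagram by $w$-passes.
\end{corollary}

\subparagraph*{Related work and proof techniques.} The closest earlier results on pass moves are individual examples certified by computer. Petronio and Zanellati~\cite{PZ} give a $120$-crossing diagram of the unknot that cannot be simplified monotonically by their moves $Z_1,Z_2,Z_3$, which encompass the Reidemeister moves and the strand rerouting used by SnapPy. He and Lunel~\cite{HeLunel} generate many diagrams of the unknot that cannot be simplified monotonically by Reidemeister moves and strictly decreasing pass moves, and they certify the same property for examples derived from~\cite{Applebaum}. These examples give no bound that grows with $n$. For Reidemeister moves alone, and for split links rather than the unknot, Lunel, de Mesmay and Spreer~\cite{Split} proved a lower bound of $\Omega(\sqrt n)$ extra crossings.

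Our diagrams combine two known ideas. As in the unknot of Freedman, He and Wang~\cite{FHW}, a knotted band ends in a noose around its own stem, and the knot is trivial because the noose can be slipped over one half of it. If the two halves are drawn side by side, a pass move does this at no cost. So, as in the examples of He and Lunel~\cite{HeLunel}, we draw the two halves on top of each other. We then replace the band by a bundle of $M$ parallel strands.

A pass move can sweep across the whole sphere, so the lower bound cannot come from the cost of dragging a strand over a complicated region. Instead we use a combinatorial certificate, which we call a \textbf{wall}. It is a copy of the core of the bundle, along which the diagram runs $M$ times, together with some local linking numbers modulo $2$. A wall forces a certain number of crossings. If the diagram has few crossings beyond these, then almost every strand can itself serve as a new wall, and an averaging argument shows that one of these walls survives the next move. The name and the spirit of this argument are borrowed from graph minor theory, where a large grid determines a big side for every small separation~\cite{RS}.

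\subparagraph*{Organization of this paper.} Section~\ref{S:prelim} defines the moves, the curves that we use as cores, and walls. In Section~\ref{S:walls} we prove that walls survive $w$-passes. We build a suitable core in Section~\ref{S:template}, and we describe the hard diagrams and deduce the main results in Section~\ref{S:examples}.

\section{Preliminaries}\label{S:prelim}

All objects are piecewise linear and in general position. Diagrams are drawn on a sphere $\Sp^2$ that cuts $\Sp^3$ into an upper and a lower ball, and $\cro(D)$ is the number of crossings of a diagram $D$. An \textbf{arc} of $D$ is the projection of an arc of the knot. Two arcs \textbf{overlap} if they share a point of the knot, so arcs can cross without overlapping.

\subparagraph*{Moves.} The following definition covers all the moves that we consider.

\begin{defn}[$w$-pass]
Let $U$ be a union of at most $w$ non-overlapping arcs of $D$, and let $R$ be the rest of $D$. Assume that $U$ is the upper strand at every crossing between $U$ and $R$, and that at most two thirds of the crossings of $D$ are crossings of $U$ with itself. Pushing the interior of $U$ into the upper ball gives a tangle with endpoints on $\Sp^2$. A \textbf{$w$-pass} replaces $U$ by the projection of any tangle isotopic to this one in the upper ball, with fixed endpoints, drawn over $R$. The same operation with upper and lower exchanged is also a $w$-pass.
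\end{defn}

A pass move is a $1$-pass, and in a diagram with at least five crossings a Reidemeister move is a $3$-pass. A flype takes place in a disk containing two arcs, so it is a $2$-pass if this disk contains at most two thirds of the crossings. Otherwise, flyping the complementary tangle is a $2$-pass, and gives the same result up to \textbf{turning over} the diagram, that is, reflecting $\Sp^2$ and switching all crossings. Turning over commutes with all our moves and preserves the number of crossings. Therefore Theorem~\ref{T:pass} follows from the case $w=3$ of Theorem~\ref{T:main}.

\subparagraph*{Templates.} A \textbf{template} is an immersed arc $\kappa:[0,1]\to\Sp^2$ with finitely many transverse double points, its \textbf{crossings}, and whose two ends abut on the interior of the arc in the shape of a letter T. The points $\kappa(0)$ and $\kappa(1)$ are the \textbf{hooks}. The image of $\kappa$ is a plane graph $\Gamma$ whose vertices are the crossings and the hooks. A \textbf{clasp} is a face bounded by two edges joining two crossings, and a crossing is \textbf{plain} if it is not on a clasp. As part of the data of a template, one branch is declared to be the upper one at each plain crossing.

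The passages through crossings cut $\kappa$ into \textbf{segments}. The segment that ends at a hook is its \textbf{shank}, and the segment that contains it in its interior is its \textbf{bar}. Of the three angles at a hook, the one between the two halves of the bar is \textbf{flat}. All other angles of $\Gamma$ are \textbf{corners}, and the corners of a face cut its boundary into \textbf{sides}.

The \textbf{features} of the template are its plain crossings, its clasps and its hooks. Each has two \textbf{windows}, which are subpaths of $\kappa$:
\begin{itemize}
\item for a plain crossing, each branch gives the union of its two segments at this crossing;
\item for a clasp, each of its edges gives the union of this edge and the segments before and after it;
\item for a hook, the windows are the shank and the bar.
\end{itemize}
The \textbf{ends} of a window are its two endpoints, except that a hook does not count as an end of its own shank window. The \textbf{gates} of a window are the segments transverse to it at its ends: the two segments of the other branch if the end is a crossing, and the bar if it is a hook.

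A \textbf{lane} is a curve running parallel and close to $\kappa$, on its left or on its right, and prolonged just beyond the bar at each end. It meets $\Gamma$ once for each passage of $\kappa$ through a crossing, once near each end, and once each time it goes by a hook on the side of the shank. We say that each of these points is \textbf{attached} to the corresponding vertex. They cut the lane into \textbf{pieces}. The first and last pieces are \textbf{caps}. The others are \textbf{chords}: each runs inside a face along one side, from the last edge of the previous side to the first edge of the next one. A chord \textbf{belongs} to the windows along which it runs, and a cap belongs only to the shank window of its hook.

A \textbf{run} is a subpath of $\kappa$ that contains no entire edge of a clasp, and that is the upper branch at all its plain crossings or the lower branch at all of them. A \textbf{track} is a sequence of consecutive pieces of a lane such that the points between them all come from a single run. We also view a track as a walk in the dual graph of $\Gamma$.

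\begin{defn}[Rigid template]
A template is \textbf{rigid} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Every face is bounded by a cycle. A face that is not a clasp has at least four sides, and at least five if it has a corner at a hook. There are at least three clasps, and they are pairwise disjoint. The shanks and bars are four different segments.
\item\label{R2} The two windows of a feature have no common segment, and each is disjoint from the gates of the other. Two given segments lie in the two windows of at most one feature. Along the two windows of a clasp, the lanes that enter the clasp have no other face in common.
\item\label{R3} Every track is the unique shortest walk between its end faces in the dual graph. The part of $\kappa$ between the two bars, endpoints included, is not a run.
\item\label{R4} If two tracks contain pieces belonging respectively to the two windows $I,I'$ of a feature, then in every face visited by both, their pieces belong respectively to $I$ and $I'$.
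\end{enumerate}
\end{defn}

\subparagraph*{Walls.} We fix a rigid template with $v$ crossings and an even integer $M$. A \textbf{copy} of $\Gamma$ is its image under a homeomorphism of $\Sp^2$. A copy \textbf{carries} a diagram $D$ if the points where $D$ meets it are grouped, in their order along $D$, into $M$ blocks, each of which crosses the same edges in the same order and direction as a lane, the lanes being traversed alternately forwards and backwards. The arc of $D$ spanned by a block is a \textbf{strand}. The copy cuts each strand into chords. The $M$ arcs between consecutive strands are the caps of $D$, and there are $M/2$ of them at each hook. We keep for $D$ all the vocabulary introduced for lanes.

A window has $M$ \textbf{lifts}, one on each strand, formed by the chords that belong to it. The exception is the shank window of a hook. It has $M/2$ lifts, each formed by a cap and the two adjacent chords. A \textbf{couple} is a pair $(A,B)$ of lifts of the two windows of one feature, and its crossings are the crossings between $A$ and $B$. By~\ref{R2}, a crossing of $D$ belongs to at most one couple.

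\begin{defn}[Wall]
A couple at a plain crossing is \textbf{odd} if the lift of the upper branch passes over the other lift an odd number of times. A couple at a clasp or a hook is \textbf{odd} if each lift passes over the other an odd number of times. A \textbf{wall} for $D$ is a copy of $\Gamma$ that carries $D$ and for which all couples are odd.
\end{defn}

An odd couple has at least one crossing in the first case, and at least two in the second. It is \textbf{exact} if it has no more. A strand $x$ is \textbf{clean} if every couple containing a chord of $x$ is exact, and every crossing on $x$ or on its two caps belongs to a couple. We set $n_M=(v+2)M^2$.

\begin{lem}\label{L:count}
If $D$ has a wall, then $\cro(D)\geq n_M$. If moreover $\cro(D)\leq n_M+k$, then all but at most $4k$ strands are clean.
\end{lem}

\begin{proof}
The couples require $M^2$ crossings at each plain crossing, $2M^2$ at each clasp and $M^2$ at each hook, which adds up to $n_M$. So the couples that are not exact and the crossings that belong to no couple number at most $k$ altogether. Each of them prevents at most four strands from being clean.
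\end{proof}

\section{Walls as an obstruction}\label{S:walls}

This section shows that a wall cannot be lost as long as the diagram stays small. Throughout, the implied constants depend only on $w$ and on the template.

\begin{proposition}\label{P:survive}
For every $w$ there is a constant $C$ with the following property. Let $k\geq1$ and $M\geq Ck$, and let $D'$ be obtained from $D$ by a $w$-pass. If $D$ has a wall and both diagrams have at most $n_M+k$ crossings, then $D'$ has a wall.
\end{proposition}

We first show that every clean strand provides a new wall, and then that one of these walls is not disturbed by the move.

\subparagraph*{Moving a wall.} In this paragraph we only assume that $\Gamma$ carries $D$ and that $x$ is a clean strand. Two pieces of $D$ in the same face are \textbf{partners} if they are
\begin{enumerate}[label=(\roman*)]
\item chords along consecutive sides of a face that is not a clasp, or
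\item chords along the two different sides of a clasp, or
\item a cap and a chord along the bar on which this cap ends.
\end{enumerate}

\begin{lem}\label{L:partners}
A chord or a cap of $x$ crosses each partner of type~(i) once, crosses each partner of type~(ii) or~(iii) twice, and has no other crossing.
\end{lem}

\begin{proof}
Partners of type~(i) have interleaved endpoints on four different sides, so they cross. Let $(A,B)$ be a couple containing a chord of $x$. It is exact, and we locate its crossings.

At a plain crossing, the lanes of $A$ and $B$ select a corner, hence a pair of partners of type~(i), which accounts for the only crossing. At a clasp, if one of the two lanes does not enter the clasp, we get such a pair at each of the two vertices. If both enter it, then by~\ref{R2} both crossings lie in the clasp, between partners of type~(ii). At a hook, if the lift of the bar is on the side of the shank, it forms a pair of type~(i) with each of the two chords of the other lift. Otherwise it is a single chord in the face with the flat angle. The other lift meets this face only in its cap, so both crossings are between partners of type~(iii).

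Every pair of partners arises from a couple in this way, and every crossing on $x$ or its caps belongs to one of these couples.
\end{proof}

\begin{lem}\label{L:order}
Let $e$ be an edge of $\Gamma$ with endpoints $u,u'$, and let $a,a'$ be points of $D\cap e$ attached to $u$ and $u'$ respectively. If one of them lies on $x$, then $u,a,a',u'$ appear in this order on $e$.
\end{lem}

\begin{proof}
Suppose that $a$ and $a'$ are reversed. There is a face $F$, not a clasp, of which $e$ is a whole side. The two chords of $F$ ending at $a$ and $a'$ run along the sides before and after $e$. They are not partners, so they do not cross. Since $a$ and $a'$ are reversed, this is only possible if their other endpoints lie on a common edge $e'$ and are reversed there too. Thus $F$ has four sides, and $e'$ is the side opposite to $e$.

By~\ref{R1}, $F$ has no corner at a hook, so $e$ and $e'$ are also whole sides of the faces beyond them. We can therefore repeat the argument in both directions. Each step advances along $x$, so the process stops, and it can only stop at a clasp. We obtain a strip of four-sided faces with a clasp at each end. The two long sides of this strip and the far edges of the two clasps form a closed walk that goes straight through every vertex. This is impossible, since $\kappa$ is an arc.
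\end{proof}

At each hook, follow $x$ along the shank, continuing into the cap if necessary, until it first crosses the lift of the bar that lies on $x$. We denote by $\Gamma_x$ the arc of $D$ that follows $x$ between these two crossings.

\begin{lem}\label{L:newwall}
The following hold for every clean strand $x$.
\begin{enumerate}[label=(\alph*)]
\item Up to a homeomorphism of $\Sp^2$ preserving $\Gamma$, the arc $\Gamma_x$ is a close parallel copy of $\Gamma$. Every other strand crosses $\Gamma\cup\Gamma_x$ like a third parallel curve, running on the left of both, between them, or on the right of both.
\item Every sufficiently close parallel copy $\Gamma'_x$ of $\Gamma_x$ carries $D$, with the same strands up to moving their endpoints. Each couple has the same crossings for $\Gamma'_x$ as for $\Gamma$. In particular, if $\Gamma$ is a wall, then so is $\Gamma'_x$.
\item Another strand passes over $\Gamma_x$ at a plain crossing exactly when it follows the upper branch. Of its two crossings with $\Gamma_x$ when it goes by a clasp, one is over and one is under. The same holds for the two crossings with $\Gamma_x$ at the ends of a cap.
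\item For different clean strands $x$ and $y$, the arcs $\Gamma_x$ and $\Gamma_y$ do not overlap.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemmas~\ref{L:partners} and~\ref{L:order}, the chords of $x$ in a face $F$ are simple, their endpoints are ordered like those of a lane, and they cross each other like those of a lane. No three of them cross pairwise, so this determines them up to a homeomorphism of $F$. Suppose that $F$ contains both a cap of $x$ and the chord of $x$ along the corresponding bar, and let $H$ be the disk between this chord and the bar. The cap crosses this chord twice and crosses no other chord of $x$. So it meets $H$ in two arcs joining the bar to the chord, and the first of them is the end of $\Gamma_x$. This proves the first sentence. The graph $\Gamma\cup\Gamma_x$ cuts the sphere into \textbf{cells}: one large cell for each face, and thin cells forming a band along the edges and vertices of $\Gamma$.

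Let $y$ be another strand. If it follows the same lane as $x$, their chords along a given side do not cross. Hence $y$ is either always closer to $\kappa$ than $x$, or always farther; inside a clasp this uses Lemma~\ref{L:order}. Together with Lemma~\ref{L:order}, this shows that on each edge of $\Gamma$ the points of $y$ are placed, relative to those of $x$, like the points of a third parallel curve. By Lemma~\ref{L:partners}, each chord or cap of $y$ crosses the same pieces of $\Gamma_x$ as that curve does, the same number of times. (A chord lying in $H$ must cross both arcs of the cap in $H$, so it crosses each exactly once.) These pieces of $\Gamma_x$ do not cross one another, so the sequence of cells visited is determined by the endpoints.

(b) The first sentence follows from~(a). When we change from $\Gamma$ to $\Gamma'_x$, a lift of a window $I$ gains or loses a short arc at each end, and this arc lies in the band along a gate of $I$. A lift of the other window $I'$, old or new, meets the band only at the vertices of $I'$ and along the edges incident to them. Since $I'$ is disjoint from the gates of $I$ by~\ref{R2}, these short arcs contain no crossing of the couple.

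(c) By the proof of Lemma~\ref{L:partners}, these crossings are those of an exact couple of the feature in question.

(d) The arcs could only overlap on a common cap, when the chords of $x$ and $y$ along the bar both lie in the face of this cap. These two chords do not cross, and the cap crosses each of them twice, in the order $x,y,y,x$ or $y,x,x,y$. One of the arcs stops at one of the first two crossings, and the other, coming from the opposite end, stops at one of the last two.
\end{proof}

By~(b), the arc $\Gamma_y$ of a strand $y$ that is clean for both $\Gamma$ and $\Gamma'_x$ does not depend on which of the two is used to define it.

\subparagraph*{Surviving a pass.} The parities in the definition of a wall behave like linking numbers.

\begin{lem}\label{L:parity}
Let a knot move by a generic homotopy during which its projection keeps crossing the same edges of $\Gamma$ in the same order. For every couple $(A,B)$, the parity of the number of times $A$ passes over $B$ changes only when $A$ goes through $B$.
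\end{lem}

\begin{proof}
Reidemeister moves between the interiors of $A$ and $B$ preserve this parity. The only other event that could change it is that the projection of one lift goes through an endpoint of the other. The endpoints of a lift of $I$ lie on gates of $I$, while a lift of $I'$ only crosses edges incident to vertices of $I'$. By~\ref{R2}, this event does not occur.
\end{proof}

For the rest of this section we are in the situation of Proposition~\ref{P:survive}, with $C$ large. By symmetry we assume that $U$ lies over $R$. For each arc $\alpha$ of $U$, we write $\alpha'$ for the arc that replaces it.

All but $2w$ strands contain no endpoint of $U$, and hence lie entirely in $U$ or entirely in $R$. Any two strands pass over each other at a clasp, so these strands all lie in the same one of the two. If they lay in $U$, then $U$ would cross itself at least $v(M-2w)^2$ times, which is more than $\frac23(n_M+k)$ because $v\geq6$. So they lie in $R$. Let $X$ be the set of clean strands which, together with their caps, lie in $R$. By Lemma~\ref{L:count}, $|X|=M-O(k)$.

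An arc $\alpha$ of $U$ passes over $\Gamma_x$ at each of their crossings, for every $x\in X$. By Lemma~\ref{L:newwall}(c), it therefore follows a track of $\Gamma_x$. We say that $\alpha$ is \textbf{steady} for $x$ if $\alpha'$ crosses the same edges of $\Gamma_x$ as $\alpha$, in the same order. We let $\delta(\alpha)$ be the number of crossings of $\alpha'$ with $R$ minus the number of crossings of $\alpha$ with $R$. Since $U$ overlaps only $O(1)$ strands and caps, it crosses itself $O(k)$ times. As $\cro(D')-\cro(D)\leq k$, we get
\begin{equation}\label{E:sum}
\sum_{\alpha}\delta(\alpha)\leq O(k).
\end{equation}
The next two lemmas bound each term from below.

\begin{lem}\label{L:never}
If $\alpha$ is steady for no strand of $X$, then $\delta(\alpha)\geq M/2-O(k)$.
\end{lem}

\begin{proof}
By~\ref{R3}, $\alpha'$ crosses each $\Gamma_x$ with $x\in X$ at least once more than $\alpha$ does. By Lemma~\ref{L:newwall}(d), it therefore suffices to show that $\alpha$ has at most $M/2+O(k)$ crossings that lie on none of these arcs.

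The crossings of $\alpha$ with the $O(k)$ strands outside $X$ and their caps number $O(k)$. The remaining ones lie on a strand $x\in X$ or on one of its caps, but outside $\Gamma_x$. Such a point lies in a cap for $\Gamma$ or for $\Gamma'_x$. So the crossing belongs to an exact couple at a hook, and there $\alpha$ is on the lift of the bar. The arc $\alpha$ contains at most one of the two crossings of such a couple, since the lift of the bar is the lower strand at the other one.

Moreover, $\alpha$ cannot have such crossings on two different lifts of bars. Otherwise it would contain everything between them, that is, with respect to $\Gamma'_x$, a whole cap or the part of a lane between the two bars. By Lemma~\ref{L:newwall}(c) and~\ref{R3}, it would then pass under $\Gamma_x$. A lift of a bar belongs to $M/2$ couples of its hook, which concludes the proof.
\end{proof}

\begin{lem}\label{L:often}
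If $\alpha$ is steady for some strand of $X$, then $\delta(\alpha)\geq -O(k)$, and $\alpha$ is steady for all but $2\delta(\alpha)+O(k)$ strands of $X$.
\end{lem}

\begin{proof}
Let $\alpha$ be steady for $z$, and use $\Gamma'_z$ as the wall of $D$. Let $D_\alpha$ be the diagram obtained from $D$ by replacing only $\alpha$ by $\alpha'$, with arbitrary crossings inside $U$. It is carried by $\Gamma'_z$. Call a strand \textbf{remote} if no lift containing one of its chords overlaps $U$. All but $O(1)$ strands are remote.

Since faces are disks, we can deform $\alpha$ into $\alpha'$ in the upper ball while it keeps crossing the same edges. It never goes through $R$. By Lemma~\ref{L:parity}, every couple containing a chord of a remote strand is still odd in $D_\alpha$. If such a couple is exact in $D$, it therefore has at least as many crossings on $\alpha'$ as it had on $\alpha$. These exact couples account for all but $O(k)$ of the crossings of $\alpha$. Hence $\delta(\alpha)\geq-O(k)$, and $\alpha'$ has at most $\delta(\alpha)+O(k)$ crossings with $R$ beyond those that these couples require. Each of them spoils the cleanness of at most two remote strands. With Lemma~\ref{L:count}, all but $2\delta(\alpha)+O(k)$ strands $x\in X$ are thus remote and clean for $\Gamma'_z$ in both $D$ and $D_\alpha$.

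For such an $x$, Lemma~\ref{L:newwall}(a) applies to both diagrams. The position of a strand relative to $\Gamma'_z$ and $\Gamma_x$ can be read at any of its points on $\Gamma'_z$, and some of these points are outside $\alpha$. So this position is the same in both diagrams, and they cross $\Gamma'_z\cup\Gamma_x$ in the same way. As they agree outside $\alpha$, the arc $\alpha$ is steady for $x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:survive}]
By Lemmas~\ref{L:never} and~\ref{L:often}, each of the at most $w$ terms of~\eqref{E:sum} is at least $-O(k)$. So each is at most $O(k)$. For $C$ large, the case of Lemma~\ref{L:never} does not occur, and by Lemma~\ref{L:often} there is a strand $x\in X$ for which all the arcs of $U$ are steady. Then $\Gamma'_x$ is a wall for $D$ and carries $D'$. It remains to check that the couples of $D'$ are odd.

Deform the old tangle into the new one by a generic homotopy in the upper ball, during which each arc keeps crossing the same edges of $\Gamma'_x$. By Lemma~\ref{L:parity}, a parity can change only when an arc of $U$ goes through an arc of $U$. A track is a shortest walk, so it visits no face twice. Hence an arc can go through itself only within a single piece, and this concerns no couple.

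Now let $\alpha$ and $\beta$ be different arcs of $U$, and close them up by disjoint arcs in the lower ball. The two tangles are isotopic, so the resulting linking number is the same at the beginning and at the end. Thus $\alpha$ goes through $\beta$ an even number of times. By~\ref{R4}, either none of these events takes place in a couple, or they all take place in the same couple. In both cases all parities are preserved.
\end{proof}

\section{From a cube to a rigid template}\label{S:template}

We now construct the core of our bundles. Let $t^*<1$ be the parameter such that $\kappa(t^*)=\kappa(1)$. We say that a template is \textbf{layered} if the bar of $\kappa(0)$ comes before $t^*$, and every crossing between $\kappa([0,t^*])$ and $\kappa([t^*,1])$ is plain, with its upper branch on $\kappa([t^*,1])$.

\begin{proposition}\label{P:template}
There exists a rigid layered template.
\end{proposition}

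The idea is to superpose two square lattices on the surface of a cube, and to turn each of them into a single closed curve by replacing its vertices with clasps. Tracks are then straight, which makes them shortest walks.

\subparagraph*{The construction.} Identify $\Sp^2$ with the boundary of $[0,9]^3$. A \textbf{belt} is its intersection with a plane $x_i=j+\frac12$, where $i\in\{1,2,3\}$ and $j\in\{0,\dots,8\}$. The belt is red if $j$ is even and blue if $j$ is odd. The belts form a $4$-regular graph $G$ with one vertex at the center of each unit square. We name each face of $G$ after the integer point that it contains. The faces at the eight vertices of the cube are red triangles, and the others are quadrilaterals. A vertex of $G$ is \textbf{pure} if its two belts have the same color.

On the facet $x_3=0$, we add the \textbf{connector}, the straight line segment through
\[
h_0=(3.5,3),\qquad p_0=(4.5,3),\qquad p_1=(5.5,3),\qquad h_1=(6.5,3),
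\]
see Figure~\ref{F:connector}. It cuts each face $(j,3)$ with $j\in\{4,5,6\}$ into a part $F_j^+$ where $x_2>3$ and a part $F_j^-$ where $x_2<3$. Let $\widehat G$ be the resulting graph.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.7]
\foreach \x in {2.5,4.5,6.5} {\draw[red,thick] (\x,1.2)--(\x,4.8);}
\foreach \x in {3.5,5.5,7.5} {\draw[blue,thick] (\x,1.2)--(\x,4.8);}
\foreach \y in {2.5,4.5} {\draw[red,thick] (2.2,\y)--(7.8,\y);}
\foreach \y in {1.5,3.5} {\draw[blue,thick] (2.2,\y)--(7.8,\y);}
\draw[line width=2pt] (3.5,3.5)--(3.5,3)--(6.5,3)--(6.5,2.5);
\foreach \x in {2.5,4.5,6.5} {\foreach \y in {2.5,4.5} {\fill[red] (\x,\y) circle (2pt);}}
\foreach \x in {3.5,5.5,7.5} {\foreach \y in {1.5,3.5} {\fill[blue] (\x,\y) circle (2pt);}}
\foreach \x/\y in {3.5/3.5,5.5/3.5,4.5/2.5,6.5/2.5}
  {\draw[dashed,thick] (\x-0.22,\y+0.22)--(\x+0.22,\y-0.22);}
\foreach \j in {4,5,6} {\node at (\j,3.24) {\small $F_\j^+$}; \node at (\j,2.74) {\small $F_\j^-$};}
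\node at (3.36,3) {\small $h_0$}; \node at (6.65,3) {\small $h_1$};
\node at (4.63,3.1) {\small $p_0$}; \node at (5.38,2.89) {\small $p_1$};
\node at (2.9,3) {\scriptsize $(3,3)$}; \node at (3,4) {\scriptsize $(3,4)$};
\node at (3,2) {\scriptsize $(3,2)$}; \node at (4,2) {\scriptsize $(4,2)$};
\end{tikzpicture}
\caption{The graph $\widehat G$ near the connector. The dots are the pure vertices, and the dashed lines point to the prescribed flanks. The thick path consists of the two bars and the segment between them.}
\label{F:connector}
\end{figure}

At each pure vertex, we choose two opposite faces, called its \textbf{flanks}. For each flank, we join the two edges bounding it into a U-turn, and we let the two U-turns cross each other twice. This creates a clasp, which is adjacent to the two flanks and gives each of them one more corner. We prescribe the following choices.
\begin{enumerate}[label=(F\arabic*)]
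\item\label{F1} Each triangle is a flank of exactly two of its three vertices.
\item\label{F2} The face $F_4^+$ is a flank of $(3.5,3.5)$, $F_4^-$ of $(4.5,2.5)$, $F_6^+$ of $(5.5,3.5)$, and $F_6^-$ of $(6.5,2.5)$.
\end{enumerate}
The other pure vertices are \textbf{free}. We choose their flanks so that the belts are turned into as few closed curves as possible. At a free vertex both U-turns then belong to the same curve, since otherwise the other choice would merge two curves. The free vertices of each color are connected to one another along belts without going through a prescribed vertex. Every curve visits a free vertex, because by~\ref{F1} no triangle becomes a closed curve. So we obtain one red curve and one blue curve.

The template $\kappa$ starts at $h_0$ in the direction of decreasing $x_2$, goes once around the blue curve, follows the connector from $h_0$ to $h_1$, leaves $h_1$ in the direction of decreasing $x_2$, and goes once around the red curve to end at $h_1$. Its flat angles are in $F_4^+$ and $F_6^-$. Red is over blue at every vertex of $G$ that is not pure, and the connector is the lower branch at $p_0$ and the upper branch at $p_1$.

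\begin{proof}[Proof of Proposition~\ref{P:template}]
The part $\kappa([t^*,1])$ is the red curve, so the template is layered. Its features correspond to the vertices of $\widehat G$. Its segments, other than the edges of clasps, correspond to the edges of $\widehat G$, except that a bar consists of two edges. The half-turn about $(5,3)$ preserves Figure~\ref{F:connector} up to colors, so we only discuss the hook $h_0$.

\emph{Property~\ref{R1}.} Each triangle gets five sides by~\ref{F1}. The faces $F_4^+$ and $F_5^\pm$ have four sides. The faces with a corner at $h_0$ are $F_4^-$, which has five sides, and $(3,3)$, which has at least five. The remaining conditions are clear.

\emph{Property~\ref{R2}.} No cycle of $\widehat G$ is made of parts of only one or two segments. Hence the two windows of a feature share no segment, and two segments lie in the two windows of at most one feature. Along a window of a clasp, the lane that enters the clasp visits only the clasp and one flank, and the two windows have different flanks.

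Suppose that a gate of a window $I$ meets the other window $I'$ of the same feature. Following $I$, then the gate, then $I'$, we obtain a cycle of $\widehat G$ made of parts of three segments. The only such cycles are the boundaries of the triangles, of $F_4^+$ and of $F_6^-$. Each of these faces is a flank of one of its vertices. There, the two segments of the cycle belong to the same window and end at different vertices of the clasp. But consecutive segments of our cycle either belong to different windows, or meet at a vertex of $\Gamma$. This is a contradiction.

\emph{Property~\ref{R3}.} The part of $\kappa$ between the bars is under at $p_0$ and over at $p_1$, so it is not a run. For the first assertion it is enough to consider maximal tracks. Place each face at its integer point, and each clasp at the center of its unit square. A step of a dual walk across the connector does not move, and every other step has $\ell^1$-length $1$.

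Given a maximal track, let $P$ be the walk obtained by deleting the clasps at its ends, if any, and let $|P|$ be its length. A clasp is adjacent only to its flanks. So it suffices to show that $P$ is the unique shortest walk between its ends, and that the distance exceeds $|P|$ when, at one or both deleted clasps, the end of $P$ is replaced by the opposite flank.

Suppose first that the run follows a belt between two consecutive pure vertices. Then $P$ makes $d\leq4$ unit steps parallel to the belt, in a plane $x_i=h$ with $h$ an integer. It turns over at most one edge of the cube and crosses the connector at most once. So $d$ is the $\ell^1$-distance between its ends, and $|P|\leq d+1$. Passing to the opposite flank at one or both ends raises the $\ell^1$-distance to $d+2$, as required.

Let $Q$ be a walk with the same ends as $P$ and $|Q|\leq|P|$. Its number of moving steps has the parity of $d$, since going through a clasp takes two steps and preserves the parity of the sum of the coordinates. So $Q$ has exactly $d$ moving steps and is monotone in each coordinate. It follows that $Q$ visits the same integer points as $P$. This is clear if $P$ is straight. If $P$ turns, then $0<h<9$ by~\ref{F1}, and $Q$ must stay on the curve $x_i=h$. If $P$ crosses the connector, then $Q$ must cross it at the same place, and $Q=P$. Otherwise $Q$ does not cross the connector either. In that case the two walks could only differ by running along different sides of the connector. But then $P$ has at most three steps, so it starts or ends in some $F_j^\pm$, which determines the side.

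The two remaining maximal runs go from $h_0$ to $(3.5,1.5)$, and along the bar from $(3.5,3.5)$ to $p_0$. Their tracks are
\[
\begin{array}{ll}
F_4^+,\ F_4^-,\ (4,2),\ \ast; &\qquad F_4^+,\ (3,3),\ (3,2),\ \ast;\\[2pt]
\text{the clasp at }(3.5,3.5),\ F_4^+,\ F_5^+; &\qquad (3,4),\ (3,3),\ F_4^-,\ F_5^-,
\end{array}
\]
where $\ast$ is either the clasp at $(3.5,1.5)$ or the next integer point straight ahead. The first track is covered by the argument above. For the other three, $|P|$ equals the $\ell^1$-distance, so $Q$ is monotone and does not cross the connector, which forces $Q=P$. The opposite flanks to consider are $(4,1)$, at distance at least $3$ from $F_4^+$, and $(3,4)$, at distance at least $3$ from $F_5^+$. Both distances exceed $|P|$.

\emph{Property~\ref{R4}.} Consider two tracks that use different windows of a feature $f$. In a face incident to $f$, the piece of either track belongs to its window, so we only need to check that they share no other face. If both follow belts, then they are parallel to the two different belts through $f$, or they leave $f$ in opposite directions along the same belt. They could then meet away from $f$ only if they ran along two edges of a triangle and both continued to the same integer point on an edge of the cube. In that case the triangle is not a flank of $f$, so by~\ref{F1} it is a flank of its other two vertices, and the tracks end in two different clasps instead. For the four tracks listed above, the claim is read off Figure~\ref{F:connector}. In particular, the first two meet the last two only in the three faces around $h_0$, and each of the last two shares at most one face with a track along the belt through $p_0$ or $p_1$.
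\end{proof}

\section{Examples}\label{S:examples}

Fix a rigid layered template and an even integer $M$. Draw $M$ parallel copies of $\kappa$, numbered $1,\dots,M$ from left to right. At a plain crossing, let the two bundles cross as prescribed by the template. At a clasp, let each bundle pass over the other once. At each hook, prolong all the copies across the bundle of the bar, the odd ones passing over it and the even ones under it. Then join their ends by caps that do not cross, in the pairs
\[
(1,2),(3,4),\dots,(M-1,M)\ \text{ at }\kappa(1),\qquad
(2,3),\dots,(M-2,M-1),(1,M)\ \text{ at }\kappa(0).
\]
The result is a knot diagram $D_M$ with $n_M$ crossings. Every cap joins an odd copy to an even one, so all couples are exact, and $\Gamma$ is a wall for $D_M$.

\begin{lem}\label{L:unknot}
The diagram $D_M$ represents the unknot.
\end{lem}

\begin{proof}
Since the template is layered, a sphere parallel to $\Sp^2$ meets the knot in only $M$ points, on the bundle just before $\kappa(t^*)$. The earlier part of the bundle and the caps at $\kappa(0)$ lie in the ball below this sphere, and the rest lies above. Shrink this ball to a small bead at the end of the upper bundle. The $M/2$ loops at $\kappa(1)$ are threaded on the bundle next to the bead, and we slide the bead through them.

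The upper bundle is now a ribbon with a free end, closed by the caps $(1,2),\dots,(M-1,M)$. Retract this end along the ribbon until it reaches the bead, and expand the bead again. Keep retracting the same end along the lower bundle. On its way, it withdraws from the loops at $\kappa(0)$. What is left is $M$ parallel segments joined by the two families of caps, which is a diagram without crossings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $C$ be an even integer given by Proposition~\ref{P:survive}, and let $M=Ck$. By Lemma~\ref{L:unknot}, $D_M$ is a diagram of the unknot, and it has $n=(v+2)C^2k^2$ crossings. Consider a sequence of $w$-passes starting from $D_M$ in which no diagram has more than $n+k$ crossings. By Proposition~\ref{P:survive}, every diagram in this sequence has a wall. By Lemma~\ref{L:count}, every one of them has at least $n$ crossings.
\end{proof}

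\begin{proof}[Proof of Corollary~\ref{C:all}]
Let $M=Ck$ as above, and tie a small copy of a fixed $m$-crossing diagram of $K$ in a chord of $D_M$. This gives a diagram of $K$ with $n_M+m$ crossings, for which $\Gamma$ is still a wall. For $k>m$, the same argument shows that more than $k-m$ extra crossings are needed to get below $n_M$ crossings.
\end{proof}

The proof of Proposition~\ref{P:survive} uses the isotopy between the old and new tangles only through their pairwise linking numbers modulo $2$. So our diagrams remain hard even for moves that are allowed to change the knot type while preserving these numbers. On the other hand, our results do not cover moves that slide a strand between two layers of a large part of the diagram, nor the changes of projection used in~\cite{CSS}. We also leave open the gap between our lower bound $\Omega(\sqrt n)$ and the upper bound $O(n^2)$.

\end{document}
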